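\documentclass[a4paper,USenglish]{lipics-v2021}
\usepackage{mathtools}
\hideLIPIcs
\nolinenumbers
\newcommand{\Win}{\mathit{Win}}
\newcommand{\inn}{\mathit{int}}
\newcommand{\go}{\mathit{go}}
\newcommand{\all}{\mathit{all}}
\newcommand{\val}{\mathit{val}}

\title{Exponential Lower Bounds for Weak Automata with Past and for Unambiguous Automata}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}

\begin{document}
\maketitle

\begin{abstract}
We prove exponential lower bounds for two standard substitutes for determinization. The first is weak alternation. Without past moves, alternating parity word automata can be made weak with quasi-polynomially many states. We show that with past moves the cost is exponential: there are two-way alternating parity automata with $O(k)$ states for which every equivalent two-way automaton with $d$ priorities has at least $(7/6)^{k/(d+1)}/O(k)$ states. The second is unambiguity. We construct unambiguous finite automata with $n$ states whose complements require $2^{n^{\varepsilon}}$ nondeterministic states, for a fixed $\varepsilon>0$. Earlier lower bounds were quasi-polynomial, which is the limit of communication arguments that cut the word once. Both of our proofs cut the word many times, and use functions that are hard overall although their certificates are small at every cut.
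\end{abstract}

\section{Introduction}

Automata on infinite words are the usual target when a temporal specification is compiled for verification or synthesis. Deterministic automata are the most convenient ones, but determinization is expensive and its general constructions are intricate~\cite{safra}. A long line of work therefore looks for structure in the specification that makes general determinization unnecessary.

For linear temporal logic ($\mathit{LTL}$), Esparza et al.~\cite{eks} obtained direct translations from their Master Theorem. Azzopardi et al.~\cite{alp} extended the theorem and the translation into Rabin automata to the logic with past ($\mathit{pLTL}$), and Lidell and Piterman~\cite{lp} added further target automata. These translations guess the limit behavior of the least and greatest fixpoint subformulae and justify the guesses from the inside out. This works because the two kinds of fixpoint are never mutually recursive: as a two-way alternating automaton, a $\mathit{pLTL}$ formula is \emph{weak}~\cite{go}.

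To carry this approach to the full fixpoint logic with past~\cite{vardi88}, one would first like to make an arbitrary two-way alternating parity automaton weak. For one-way automata that step is fairly cheap. It is quadratic for the B\"uchi condition~\cite{kv}, and quasi-polynomial for the parity condition~\cite{bl,djl}. For two-way automata one can pass through nondeterministic automata at an exponential cost~\cite{vardi98,kv}, but we know of no earlier superpolynomial lower bound. The succinctness theorem of Markey~\cite{markey} does not give one, as it concerns targets that cannot look back.

Another way around determinization is \emph{unambiguity}. The tableau of a $\mathit{pLTL}$ formula has at most one accepting run on each word, and such automata can replace deterministic ones in the analysis of Markov chains~\cite{bkkmw}. A formula can be negated for free, so it is natural to ask whether unambiguity alone makes complementation cheap. Colcombet~\cite{colcombet} conjectured a polynomial bound on finite words. Raskin~\cite{raskin} refuted this, and G\"o\"os et al.~\cite{gky} proved a lower bound of $n^{\tilde\Omega(\log n)}$. The upper bound is $\sqrt{n+1}\cdot 2^{n/2}$~\cite{ik}, which left open whether the true cost is quasi-polynomial or exponential.

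The two questions share an obstacle. The usual lower bound cuts the word in two and measures the communication across the cut. For an unambiguous automaton with $n$ states, $O(\log^2 n)$ bits always suffice~\cite{yannakakis}. For a two-way parity automaton, both acceptance and rejection have certificates of polynomial length at a cut, so polynomially many bits suffice~\cite{auy}. One cut thus cannot give an exponential bound in either case.

In this paper, we show that both costs are exponential. We give the two players many alternating segments of the word, so that a small automaton yields a protocol with little communication \emph{per segment}. We then construct functions whose certificates read only one variable of each segment, while the task under study needs many variables per segment on average. This gives our two contributions.
\begin{itemize}
\item There are two-way alternating parity automata with $O(k)$ states and letters for which every equivalent two-way weak, or even B\"uchi, automaton has $2^{\Omega(k)}$ states. More generally, reducing the number of priorities to $d$ costs $(7/6)^{k/(d+1)}/O(k)$ states (Theorem~\ref{thm:weak}).
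\item There are unambiguous automata with $n$ states over two letters whose complements need $2^{n^{\varepsilon}}$ nondeterministic states, on finite as well as infinite words (Theorem~\ref{thm:ufa}).
\end{itemize}

Section~\ref{sec:prelim} fixes notation and states the two lifting theorems that we import from communication complexity. Section~\ref{sec:interleave} relates automata to protocols on interleaved inputs. Section~\ref{sec:gadget} constructs a hard function from nested fixpoints, and Section~\ref{sec:weak} evaluates it with a small two-way automaton. Section~\ref{sec:ufa} treats unambiguous automata. Section~\ref{sec:discussion} describes the origins of the techniques and what remains open. All proofs are in Appendix~\ref{app:proofs}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Infinite Words and Automata}

A \emph{two-way automaton}, short for two-way alternating parity automaton, over an alphabet $\Sigma$ is a tuple $(Q,q_0,\delta,\pi,E)$. Here $q_0\in Q$ is the initial state, $\pi:Q\to\mathbb N$ assigns priorities, and $E\subseteq Q$. For $q\in Q$ and $\sigma\in\Sigma$, the transition $\delta(q,\sigma)$ is a positive Boolean formula over the atoms $Q\times\{-1,0,1\}$, possibly $\top$ or $\bot$.

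Acceptance of a word $\sigma_0\sigma_1\dots$ is a game between Even and Odd on the vertices $(q,t)$ with $t\ge-1$. The vertex $(q,t)$ has priority $\pi(q)$. At $(q,t)$ with $t\ge0$, Even chooses a set of atoms of $\delta(q,\sigma_t)$ that satisfies this formula. Odd chooses an atom $(q',e)$ from the set, and the play \emph{enters} $(q',t+e)$. A player who has no choice available loses. A play entering $(q,-1)$ ends, and Even wins it iff $q\in E$; this accommodates both the strong and the weak yesterday operator. Even wins an infinite play iff the largest priority seen infinitely often is even. The word is accepted iff she has a winning strategy from $(q_0,0)$.

The automaton has \emph{$d$ priorities} if $|\pi(Q)|=d$. It is a \emph{B\"uchi} automaton if $\pi(Q)\subseteq\{1,2\}$. It is \emph{weak} if all states on any cycle of its transition graph have the same priority. A weak automaton becomes an equivalent B\"uchi automaton when odd priorities are replaced by $1$ and even ones by $2$.

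To \emph{stop} a game at a set $V$ of vertices with \emph{target} $X$ is to end each play as soon as it enters a vertex of $V$, with Even winning iff that vertex lies in $X$. The starting vertex does not count as entered. Stopped games are parity games and hence determined~\cite{ej}. We use the following standard fact.

\begin{lemma}
\label{lem:fix}
Consider a possibly stopped game in which the vertices that do not end the play have priority at most $p$. Let $V$ consist of those with priority $p$. For $Y\subseteq V$, let $\Phi(Y)$ be the set of vertices of $V$ from which Even wins when the game is also stopped at $V$ with target $Y$. Then the set of vertices of $V$ from which Even wins is the greatest fixpoint of $\Phi$ if $p$ is even, and the least fixpoint if $p$ is odd.
\end{lemma}

We also use one-way nondeterministic automata on finite words (NFA) and with B\"uchi acceptance on infinite words (NBA). They may have several initial states. They are \emph{unambiguous} (UFA, UBA) if no word has two accepting runs.

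\subsection{Queries and Communication}

Let $f:\{0,1\}^N\to\{0,1\}$. We write $D(f)$ for the least depth of a decision tree computing $f$. A set $F$ of variables \emph{certifies} $z\in f^{-1}(0)$ if $f$ is $0$ on all inputs that agree with $z$ on $F$. We write $C_0(f)$ for the least number such that every $z\in f^{-1}(0)$ is certified by a set of at most that size. Logarithms are binary.

In the \emph{lifted} function $\hat f$, every variable $v$ is split between two players. Alice holds a \emph{pointer} $\alpha_v\in\{0,1\}^m$, and Bob holds a \emph{table} $\beta_v:\{0,1\}^m\to\{0,1\}$. We put
\[
\hat f(\alpha,\beta)\coloneqq f\bigl(\beta_1(\alpha_1),\dots,\beta_N(\alpha_N)\bigr).
\]
A \emph{rectangle} is the product of a set of inputs of Alice and a set of inputs of Bob.

\begin{theorem}[Lifting]
\label{thm:lift}
There is a constant $\kappa\ge2$ such that the following holds for all $N\ge\kappa$ and all non-constant $f:\{0,1\}^N\to\{0,1\}$, with $m=\lceil\kappa\log N\rceil$.
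\begin{enumerate}
\item Every deterministic protocol for $\hat f$ uses at least $D(f)/\kappa$ bits in the worst case~\cite{rm,gpw}.
\item If $\hat f^{-1}(0)$ is a union of $r$ rectangles, then $\log r\ge C_0(f)/\kappa$~\cite{glmwz,goos}.
\end{enumerate}
\end{theorem}

The cited theorems give an additional factor $\log N$, which we do not need. The second is stated there for a gadget with $O(\log N)$ input bits per player. Any such gadget is a restriction of the pointer-and-table gadget, so the bound carries over. We fix $\kappa$ and this choice of $m$ throughout.

\section{Interleaving the Input}
\label{sec:interleave}

We first bound the communication needed to simulate a two-way automaton on a word that is divided into many segments. It is essential that the bound is almost linear in the number of segments. Iterating the nested fixpoints over the whole word would not achieve this. Instead, we stabilize the two halves of the word separately and only then revise the values at the midpoint.

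\begin{lemma}
\label{lem:protocol}
Let $\mathcal B$ be a two-way automaton with $s$ states and $d$ priorities, and let $n\ge2$. Consider words $u_1\#u_2\#\cdots\#u_n$ whose segments $u_i$ are non-empty and where only $u_n$ is infinite. Suppose that each segment is given to Alice or to Bob according to a fixed assignment. Then acceptance by $\mathcal B$ can be decided by a deterministic protocol with at most
\[
1+2sn\bigl((3s+1)\lceil\log n\rceil\bigr)^d
\]
bits.
\end{lemma}

For one-way automata we need a way to say that a certificate is small at every cut.

\begin{definition}[Scanners]
Let the variables of a function be partitioned into non-empty \emph{columns} $V_1,\dots,V_T$. A \emph{scanner} has finitely many states, one initial state, and a set of accepting states. At step $t=1,\dots,T$ it reads one variable of $V_t$, determined by $t$ and its current state. Its next state is determined by $t$, its current state, and the value read. It accepts if its last state is accepting.
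\end{definition}

\begin{lemma}
\label{lem:scanner}
Let $f$ be a non-constant function of $N\ge\kappa$ variables, arranged in $T$ columns. Suppose that $f^{-1}(1)$ is the disjoint union of the sets accepted by $r$ scanners with at most $s$ states each. Then there is a UFA over $\{0,1\}$ with $(rsN)^{O(1)}$ states such that every NFA for its complement has at least
\[
2^{\,C_0(f)/(\kappa(2T+1))}
\]
states. The same holds with UBA and NBA in place of UFA and NFA.
\end{lemma}

It remains to find suitable functions. For Lemma~\ref{lem:protocol} we need $D(f)$ to be much larger than $n$, and for Lemma~\ref{lem:scanner} we need $C_0(f)$ to be much larger than $T$.

\section{Encoding Queries in Nested Fixpoints}
\label{sec:gadget}

A \emph{gate} with hidden bits $u$ and $v$ is the monotone function
\[
G(y,y')\coloneqq(y\land y')\lor(y\land u)\lor(y'\land v).
\]
It returns $u$ on input $(1,0)$ and $v$ on input $(0,1)$. On the other two inputs it reveals nothing. Thus a gate holds two bits, but a single evaluation uses at most one of them. We connect six gates so that any decision tree for the result needs seven queries.

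Let $\Gamma$ be the set of the six ordered pairs $ab$ of distinct elements of $\{1,2,3\}$. Whenever $a$ and $b$ are given, $c$ denotes the third element. Each $ab\in\Gamma$ has a gate $G_{ab}$ with hidden bits $u_{ab}$ and $v_{ab}$.

\begin{definition}[The basic function]
For $R,Z\in\{0,1\}^\Gamma$, let
\[
\Psi(R,Z)_{ab}\coloneqq G_{ab}(R_{ba}\lor R_{bc},\,Z_{ac}).
\]
Let $R^*\coloneqq\nu R.\,\mu Z.\,\Psi(R,Z)$, where $\nu$ and $\mu$ denote greatest and least fixpoints. Define
\[
h(u,v)\coloneqq\bigvee_{a}\ \bigwedge_{b\ne a}R^*_{ab}.
\]
\end{definition}

The function has a direct description. View $u$ as a directed graph on $\{1,2,3\}$, with an edge from $a$ to $b$ iff $u_{ab}=1$. Let $P$ be the set of nodes from which an infinite path starts.

\begin{lemma}
\label{lem:h}
We have $h(u,v)=1$ iff there is an $a\in P$ such that $v_{ab}=1$ for all $b\notin P$. Moreover, $D(h)\ge7$.
\end{lemma}

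\begin{example}
Let the only edges be those between $1$ and $2$, in both directions. Then $P=\{1,2\}$ and $h=v_{13}\lor v_{23}$. In the fixpoint, gate $13$ has input $(0,1)$, so its relevant bit is $v_{13}$. An algorithm that does not yet know $P$ cannot tell this, and may have spent a query on $u_{13}$.
\end{example}

We amplify the gap by composition. Let $f_0$ be a single variable. Let $f_i$ be $h$ applied to twelve copies of $f_{i-1}$ on disjoint variables. For $g\in\Gamma$, the copy substituted for $u_g$ is labeled $(g,0)$, and the copy substituted for $v_g$ is labeled $(g,1)$. Following the labels from the outside in, each of the $12^k$ variables of $f_k$ is addressed by a \emph{leaf} $\lambda=(g_k,\dots,g_1)\in\Gamma^k$ and a \emph{mode} $x=(x_k,\dots,x_1)\in\{0,1\}^k$.

\begin{lemma}
\label{lem:depth}
$D(f_k)\ge7^k$.
\end{lemma}

There are only $6^k$ leaves, so a decision tree must make $(7/6)^k$ queries per leaf on average in the worst case.

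\section{From Parity to Weak Automata}
\label{sec:weak}

Fix $k$ with $N\coloneqq12^k\ge\kappa$, and note that $m=O(k)$. We encode an input $(\alpha,\beta)$ of $\hat f_k$ as a word with two segments per leaf. We then describe an automaton $\mathcal A_k$ with $O(k)$ states that evaluates it. The automaton does not store the current mode, which would take $2^k$ states. It finds each bit of the mode by walking back to the gate that supplies it.

\subsection{The Words}

The alphabet consists of the following $O(k)$ letters, for $1\le i\le k$, $1\le j\le m$, $e\in\{0,1\}$ and $g\in\Gamma$:
\begin{itemize}
\item the delimiters $\vdash$, $\dashv$ and $\#$, and the \emph{markers} $c_i^g$ of level $i$;
\item the \emph{body letters} $y_i^e$ and $p_j^e$;
\item the \emph{head letters} $[o_0]$ and $[p_j^e]$.
\end{itemize}
A \emph{rule} is a head letter followed by body letters. For each leaf $\lambda$ we form two lists of rules.
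\begin{itemize}
\item Alice's list $A_\lambda$ contains, for every mode $x$ and every $j\le m$, the rule
\[
[p_j^e]\;y_1^{x_1}\cdots y_k^{x_k},\qquad\text{where $e$ is bit $j$ of $\alpha_{\lambda,x}$.}
\]
\item Bob's list $B_\lambda$ contains, for every mode $x$ and every $\eta\in\{0,1\}^m$ with $\beta_{\lambda,x}(\eta)=1$, the rule
\[
[o_0]\;y_1^{x_1}\cdots y_k^{x_k}\;p_1^{\eta_1}\cdots p_m^{\eta_m}.
\]
\end{itemize}
The \emph{block} of level $0$ for $\lambda$ is ${\vdash}\,A_\lambda\,\#\,B_\lambda\,{\dashv}\,\#$. For $i\ge1$, the block of level $i$ for $(g_k,\dots,g_{i+1})$ is
\[
c_i^{12}W_{12}\;c_i^{13}W_{13}\;c_i^{21}W_{21}\;c_i^{23}W_{23}\;c_i^{31}W_{31}\;c_i^{32}W_{32},
\]
where $W_g$ is the block of level $i-1$ for $(g_k,\dots,g_{i+1},g)$. The word $w(\alpha,\beta)$ is the block of level $k$ followed by ${\vdash}^\omega$. The letters $\#$ divide it into $2\cdot6^k+1$ non-empty segments. The odd-numbered segments depend only on $\alpha$, and the even-numbered ones only on $\beta$.

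\subsection{The Automaton}

The main states of $\mathcal A_k$ are $o_0$, the states $p_j^e$, and $o_i,r_i,z_i,y_i^0,y_i^1$ for $1\le i\le k$. Thus every body letter is also the name of a state. The initial state is $o_k$, and $E=\varnothing$. We put $\pi(r_i)\coloneqq2i$ and $\pi(z_i)\coloneqq2i-1$. All other states, including the auxiliary ones below, have priority $0$. Unspecified transitions are $\bot$.

For $q\in\{r_i,z_i\}$ and $g\in\Gamma$, the atom $\go_i(g,q)$ starts the following deterministic walk at the current position. Move left until $c_i^{12}$ is read, then move right until $c_i^g$ is read, and switch there to $q$. Each walk needs two auxiliary states. Inside a block of level $i$, it ends at the marker $c_i^g$ of that block. The transitions of level $i\ge1$ are
\begin{align*}
\delta(o_i,c_i^{12})&\coloneqq\bigvee_a\ \bigwedge_{b\ne a}\go_i(ab,r_i),\\
\delta(r_i,c_i^{g})=\delta(z_i,c_i^{g})&\coloneqq\bigl((y_i^0,0)\land(y_i^1,0)\bigr)\lor\Bigl(\bigl((y_i^0,0)\lor(y_i^1,0)\bigr)\land(o_{i-1},1)\Bigr),\\
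\delta(y_i^0,c_i^{ab})&\coloneqq\go_i(ba,r_i)\lor\go_i(bc,r_i),\\
\delta(y_i^1,c_i^{ab})&\coloneqq\go_i(ac,z_i).
\end{align*}
On every letter other than a marker of level $i$, the state $y_i^e$ moves left and stays in $y_i^e$.

At level $0$, the state $o_0$ and the states $p_j^e$ look for a rule that derives them. Such a state $q$ moves left until it reads $\vdash$, and then switches to an auxiliary state $\vec q$. This state has the transitions
\[
\delta(\vec q,[q])\coloneqq(\all,1)\lor(\vec q,1),\qquad\delta(\vec q,{\dashv})\coloneqq\bot,
\]
and moves right on all other letters. The auxiliary state $\all$ checks the body of the chosen rule. For a body letter $q'$ we put $\delta(\all,q')\coloneqq(q',0)\land(\all,1)$, and on all other letters its transition is $\top$.

\begin{lemma}
\label{lem:correct}
The automaton $\mathcal A_k$ accepts $w(\alpha,\beta)$ iff $\hat f_k(\alpha,\beta)=1$.
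\end{lemma}

Together with Lemmas~\ref{lem:protocol} and~\ref{lem:depth}, this gives the first main result.

\begin{theorem}
\label{thm:weak}
For all sufficiently large $k$, the two-way automaton $\mathcal A_k$ has $O(k)$ states, $O(k)$ letters and $2k+1$ priorities, and every equivalent two-way automaton with $d$ priorities has at least
\[
\frac{(7/6)^{k/(d+1)}}{20\kappa k}
\]
states. In particular, every equivalent two-way weak or B\"uchi automaton has $2^{\Omega(k)}$ states.
\end{theorem}

The bound is superpolynomial whenever $d=o(k/\log k)$. For weak targets a single exponential is the right order, since $2^{k^{O(1)}}$ states suffice~\cite{vardi98,kv}. In logical terms, $\mathcal A_k$ is a system of $O(k)$ fixpoint equations with past. The alternation in this system cannot be removed at subexponential cost, even if the result may use past operators and share subformulae.

\section{Complementing Unambiguous Automata}
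\label{sec:ufa}

We now construct a function for Lemma~\ref{lem:scanner}. We first find two mutually exclusive properties that scanners can verify, together with an input on which neither is cheap to rule out. We then remove the ambiguity by writing the name of the right scanner into the input.

\subsection{Boards}

Let $g\ge8$ be a multiple of $4$. Put $K\coloneqq g^3/4$ and $L\coloneqq\lceil g^2\ln(4g^2)\rceil$. Let $T$ be the least multiple of $g$ with $T\ge2L+g^2$, so that $T=O(g^2\log g)$. A \emph{board} is a binary matrix with $g^2$ rows and $T$ columns. The words $11$ and $0^g$ are called \emph{defects}. We consider two types of scanners on boards.
\begin{itemize}
\item A scanner of \emph{type 1} is given by a row. It accepts iff no defect occurs as a factor of this row.
\item A scanner of \emph{type 0} is given by a \emph{schedule}: a sequence $\rho_1,\dots,\rho_L$ of rows in which every row occurs. It reads row $\rho_1$ from the first column until it has seen a defect. From the next column on, it reads row $\rho_2$ until it has seen a defect there, and so on. It accepts iff it finds all $L$ defects within the $T$ columns, and it ignores any remaining columns.
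\end{itemize}
Each of these scanners has $g^{O(1)}$ states. A scanner of type 0 verifies that every row has a defect, so no board is accepted by scanners of both types. There are exponentially many schedules, but polynomially many suffice for our purpose.

\begin{lemma}
\label{lem:board}
There is a family $\mathcal S$ of $g^{O(1)}$ scanners of types 0 and 1 with the following properties.
\begin{enumerate}
\item No scanner in $\mathcal S$ accepts the all-zero board.
\item For every set $F$ of at most $K$ cells and every $e\in\{0,1\}$, some board that is zero on $F$ is accepted by a scanner of type $e$ in $\mathcal S$.
\end{enumerate}
\end{lemma}

Informally, to rule out type 1 one must exhibit a long defect $0^g$ in every row. To rule out type 0 one must force the scanner to look for many long defects, by excluding the short ones. A random schedule rarely meets the excluded cells. Both tasks therefore need about $g^3$ cells, although there are only about $g^2$ columns.

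\subsection{The Unambiguous Automaton}

Give the scanners in $\mathcal S$ distinct binary names of a common length $\tau=O(\log g)$. Let $\ell\coloneqq\lceil\log(K+1)\rceil$. The function $\mathit{sheet}_g$ has the following variables: $\ell$ boards, and a \emph{field} $(a,i)$ of $\tau$ bits for every \emph{address} $a\in\{0,1\}^\ell$ and every $i\le\ell$. Its value is $1$ iff there is an address $a$ such that, for every $i\le\ell$, the field $(a,i)$ names a scanner of type $a_i$ in $\mathcal S$ that accepts board $i$.

The columns come in $\ell$ groups. Group $i$ starts with $\tau$ columns, of which the $j$th contains bit $j$ of the fields $(a,i)$ for all $a$. It continues with the $T$ columns of board $i$.

\begin{lemma}
\label{lem:sheet}
The function $\mathit{sheet}_g$ has $g^{O(1)}$ variables in $O(g^2\log^2g)$ columns. Its set of $1$-inputs is the disjoint union of the sets accepted by $g^{O(1)}$ scanners with $g^{O(1)}$ states each. Moreover, $C_0(\mathit{sheet}_g)>g^3/4$.
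\end{lemma}

Lemma~\ref{lem:scanner} now gives the second main result.

\begin{theorem}
\label{thm:ufa}
There is an $\varepsilon>0$ such that, for all sufficiently large $n$, some UFA over $\{0,1\}$ with at most $n$ states has a complement for which every NFA has at least $2^{n^\varepsilon}$ states. The same holds for UBA and NBA.
\end{theorem}

The automata are simple. Each is a disjoint union of deterministic automata, and its verdict depends only on a prefix of bounded length. In particular, the languages of infinite words in Theorem~\ref{thm:ufa} are definable in $\mathit{LTL}$.

\section{Discussion}
\label{sec:discussion}

We showed that two operations which are free for $\mathit{pLTL}$ formulae become exponential just outside that setting. Obtaining a weak automaton is exponential once past and fixpoint alternation are both allowed. Negation is exponential once only the unambiguity of the tableau is retained. An extension of the direct translations of~\cite{eks,alp} to the fixpoint logic with past therefore cannot start by making its input weak, unless it accepts an additional exponential at that step. This does not exclude direct translations that handle alternation by other means.

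Several ingredients come from elsewhere. Counting communication over many alternating segments is a classical method for oblivious branching programs~\cite{am}. The use of lifting for unambiguous automata is due to G\"o\"os et al.~\cite{gky}, following G\"o\"os~\cite{goos}; their argument cuts the word once. The cyclic wiring of $h$ was suggested by the three-party process without causal order of Baumeler and Wolf~\cite{bw}, whose effect on query complexity was studied by Abbott et al.~\cite{amp}. Lemma~\ref{lem:depth} uses the known composition rule for decision trees~\cite{tal}.

The outline of Section~\ref{sec:ufa} follows Balodis et al.~\cite{bbgjk}. They also start from a partial function with an input on which both values are hard to rule out, and make it total with the cheat sheets of Aaronson et al.~\cite{abk}. Our boards are modeled on their constructions. The additional requirement here is that certificates are checked one column at a time with little memory. The selection of few schedules is the sampling argument of Newman~\cite{newman}. An exponential bound for complementing two-way nondeterministic automata was recently announced~\cite{openai}; it concerns a different model, and we do not use it.

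We have not optimized the base $7/6$ or the exponent $\varepsilon$, and we do not know whether complementing a UFA requires $2^{\Omega(n)}$ states. We also leave open whether two-way B\"uchi automata can be made weak at polynomial cost. By Lemma~\ref{lem:protocol}, an exponential lower bound for that translation would need doubly exponentially many segments if proved by our method.

\appendix
\section{Omitted Proofs}
\label{app:proofs}

\subsection{Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:fix}]
Let $p$ be even, and let $W$ be the set of vertices of $V$ from which Even wins. A winning strategy only enters vertices of $V$ that lie in $W$, so $W\subseteq\Phi(W)$. Conversely, let $Y\subseteq\Phi(Y)$. From a vertex of $Y$, Even plays her strategy for the stopped game and restarts whenever the play enters $V$. With finitely many restarts she wins in the last phase. With infinitely many she wins because $p$ is even. Hence $Y\subseteq W$, and $W$ is the greatest fixpoint. For odd $p$, exchange the players and use determinacy.
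\end{proof}

\subsection{Section~\ref{sec:interleave}}

We prove the protocol bound by induction on the number of priorities. The induction has to cover arbitrary intervals of segments and arbitrary targets.

\begin{proof}[Proof of Lemma~\ref{lem:protocol}]
Let $p_1<\dots<p_d$ be the priorities. Let $t_1<\dots<t_{n-1}$ be the positions of the separating letters $\#$, and put $t_0=-1$ and $t_n=\infty$. Let $S_a$ be the set of vertices at position $t_a$, with $S_n=\varnothing$. An \emph{interval} is a pair $J=(a,b)$ with $0\le a<b\le n$. Its length is $|J|=b-a$, its \emph{ends} are $S_a\cup S_b$, and $\inn(J)$ is the set of vertices $(q,t)$ with $t_a<t<t_b$. A play cannot leave $\inn(J)$ without entering an end.

A set of vertices is \emph{shared} if both players know its part in each $S_a$, and the owner of each segment knows its part in that segment. Positions are referred to relative to the separators, so the lengths of the segments need not be communicated.

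For $0\le j\le d$, the \emph{$(j,J)$-game} is the acceptance game stopped at the ends of $J$ and at all vertices whose priority is not among $p_1,\dots,p_j$. Let $\Win_j(J,X)$ be the set of vertices of $\inn(J)$ from which Even wins this game with target $X$. We prove the following claim.
\begin{quote}
If $X$ is shared, then the players can make $\Win_j(J,X)$ shared with at most $|J|\,\gamma_j$ bits, where $\gamma_j\coloneqq2s\bigl((3s+1)\lceil\log n\rceil\bigr)^j$.
\end{quote}
The lemma follows with $j=d$, $J=(0,n)$ and $X=E\times\{-1\}$. One further bit announces the result at $(q_0,0)$.

For $j=0$, plays end after one move. The owner of a segment can evaluate its vertices alone. To evaluate the vertices at a separator, the players announce $X$ at the two adjacent positions, which takes $2s$ bits.

Let $j>0$ and suppose that $p_j$ is even. For odd $p_j$, the same procedure with the players of the game exchanged computes the complementary set, by determinacy. Put $W\coloneqq\Win_j(J,X)$. For $Y\subseteq\inn(J)$, let $X[Y]$ be the set that agrees with $Y$ on the vertices of $\inn(J)$ of priority at most $p_j$, and with $X$ on all other vertices. For a subinterval $I$ of $J$, put
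\[
\Phi_I(Y)\coloneqq\Win_{j-1}(I,X[Y]).
\]
This operator is monotone, and it depends on $Y$ only in $\inn(I)$ and at the ends of $I$. Call $Y$ \emph{stable on $I$} if $Y\cap\inn(I)\subseteq\Phi_I(Y)$. We need three facts.

\emph{(i) If $W\subseteq Y$, then $W\cap\inn(I)\subseteq\Phi_I(Y)$.} Let Even follow her winning strategy for the $(j,J)$-game. Every vertex entered either ends that game and lies in $X$, or does not end it and lies in $W$. In both cases it lies in $X[Y]$. She therefore also wins the $(j-1,I)$-game, which can only stop earlier.

\emph{(ii) If $Y$ is stable on $J$, then $Y\subseteq W$.} From a vertex of $Y$, Even plays a strategy witnessing membership in $\Phi_J(Y)$. If that game stops, then either the $(j,J)$-game ends in $X$, or the play has entered a vertex of $Y$ with priority $p_j$. In the latter case she restarts. Infinitely many restarts are winning because $p_j$ is even.

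\emph{(iii) Let $I$ be split at $S_c$ into $I'$ and $I''$. If $Y$ is stable on $I'$ and $I''$, and $Y\cap S_c\subseteq\Phi_I(Y)$, then $Y$ is stable on $I$.} From a vertex of $Y\cap\inn(I')$, Even plays her strategy for $\Phi_{I'}(Y)$. If that game stops, it stops in $X[Y]$. Either this also ends the $(j-1,I)$-game, or the vertex lies in $Y\cap S_c$. In the latter case she continues with her strategy for $\Phi_I(Y)$. The argument for $I''$ is the same.

The players maintain a shared set $Y\supseteq W$, initially $\inn(J)$. Split $J$ recursively into halves, as evenly as possible. The following procedure $\mathrm{Stab}(I)$ makes $Y$ stable on an interval $I$ of this splitting. It only deletes vertices, and only from $\inn(I)$.
\begin{itemize}
\item If $I$ has been processed before, and $Y$ has not changed at the ends of $I$ since then, do nothing.
\item Otherwise, if $|I|=1$, the owner of the segment replaces $Y\cap\inn(I)$ by its largest subset for which the resulting $Y$ is stable on $I$. This needs no communication.
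\item Otherwise, let $I$ be split at $S_c$ into $I'$ and $I''$. Call $\mathrm{Stab}(I')$ and $\mathrm{Stab}(I'')$. Compute $\Phi_I(Y)$ by the inductive hypothesis, and delete from $Y$ the vertices of $S_c$ outside it. Repeat this round until a round deletes nothing from $S_c$.
\end{itemize}
The first case is sound because $Y\cap\inn(I)$ changes only during calls of $\mathrm{Stab}(I)$. In the second case the largest subset exists by monotonicity. It contains $W\cap\inn(I)$, since by (i) that subset is one of the candidates. In the third case, (i) preserves $W\subseteq Y$, and (iii) gives stability at the end. After $\mathrm{Stab}(J)$ we therefore have $Y=W$, by (ii). The control flow depends only on the parts of $Y$ at the separators, which both players know.

It remains to count bits. The ends of $I$ contain at most $2s$ vertices, and $Y$ only shrinks. Hence at most $2s+1$ calls of $\mathrm{Stab}(I)$ do anything. Each round is either the last one of its call or deletes one of the $s$ vertices of $S_c$. So $I$ has at most $3s+1$ rounds in total. Apart from the recursive calls, each round costs at most $|I|\,\gamma_{j-1}$ bits. The intervals of length at least two lie on at most $\lceil\log n\rceil$ levels of the splitting, and each level has total length at most $|J|$. The total cost is at most $(3s+1)\lceil\log n\rceil\,|J|\,\gamma_{j-1}=|J|\,\gamma_j$.
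\end{proof}

For scanners, the point is that the automaton has to remember only one pointer at a time.

\begin{proof}[Proof of Lemma~\ref{lem:scanner}]
Encode $(\alpha,\beta)$ column by column. For each column, list first the pointers of its variables and then their tables. This is a bijection between the inputs of $\hat f$ and the binary words of length $\Lambda\coloneqq N(m+2^m)=N^{O(1)}$. Let $\mathcal L$ be the set of encodings of $\hat f^{-1}(1)$.

A scanner is simulated by a deterministic automaton that counts the position and stores the scanner's state. In each column it also stores the pointer of the variable to be read, and then takes the corresponding bit of that variable's table. It needs $O(\Lambda s2^m)$ states and accepts only words of length $\Lambda$. The $r$ automata obtained in this way have disjoint languages. Their disjoint union is therefore a UFA for $\mathcal L$ of the required size.

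Consider an NFA with $n'$ states for the complement of $\mathcal L$. An encoding consists of $2T$ segments, which alternately depend only on $\alpha$ and only on $\beta$. Fix a sequence of $2T+1$ states whose first state is initial and whose last state is accepting. The inputs on which the NFA has a run through these states at the segment boundaries form a rectangle. The union of these rectangles is $\hat f^{-1}(0)$. Theorem~\ref{thm:lift} gives $(2T+1)\log n'\ge C_0(f)/\kappa$.

For infinite words, let the accepting states of the deterministic automata loop on both letters. This gives a UBA for $\mathcal L\{0,1\}^\omega$. Given an NBA for the complement, apply the same argument to the encodings followed by $0^\omega$. The last state of each sequence is now required to have an accepting run on $0^\omega$.
\end{proof}

\subsection{Section~\ref{sec:gadget}}

We compute the inner fixpoint first. The query bound then follows from three restrictions of $h$, at least one of which survives any first query.

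\begin{proof}[Proof of Lemma~\ref{lem:h}]
Fix $R$. Put $\rho_a\coloneqq R_{ab}\lor R_{ac}$ and $\sigma_a\coloneqq(\rho_b\land u_{ab})\lor(\rho_c\land u_{ac})$. The equations $Z=\Psi(R,Z)$ split into one pair for each $a$:
\[
Z_{ab}=(\rho_b\land u_{ab})\lor\bigl(Z_{ac}\land(\rho_b\lor v_{ab})\bigr),\qquad
Z_{ac}=(\rho_c\land u_{ac})\lor\bigl(Z_{ab}\land(\rho_c\lor v_{ac})\bigr).
\]
If $\sigma_a=0$, the least solution is zero. If $\sigma_a=1$, say with $\rho_b\land u_{ab}=1$, the only solution is $Z_{ab}=1$ and $Z_{ac}=\rho_c\lor v_{ac}$. In all cases the least solution satisfies
\[
Z_{ab}=\sigma_a\land(\rho_b\lor v_{ab})\qquad\text{and}\qquad Z_{ab}\lor Z_{ac}=\sigma_a.
\]
Each step of the outer iteration thus replaces $\rho$ by $\sigma$. The iteration starts from the all-one vector. After $n$ steps, $\rho_a=1$ iff a path of length $n$ starts at $a$. In the limit, $\rho$ and $\sigma$ both describe $P$. Hence $R^*_{ab}=1$ iff $a\in P$ and either $b\in P$ or $v_{ab}=1$. This proves the first statement.

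Fix $c$, let $a,b$ be the other two nodes, and set $u_{ac}=u_{bc}=0$. The only possible cycle is then the one through $a$ and $b$. If it is present, $c\in P$ iff $c$ has an outgoing edge. So $h$ restricts to
\[
h_c\coloneqq u_{ab}\land u_{ba}\land(u_{ca}\lor u_{cb}\lor v_{ac}\lor v_{bc}).
\]
This function needs six queries. The adversary answers $1$ for $u_{ab}$ and $u_{ba}$, answers $0$ for the first three of the other variables to be queried, and answers $1$ for the last of them. Both values remain possible as long as one of the six variables is unqueried.

Now answer the first query of a decision tree for $h$ with $0$. If the query was $u_{ac}$, this answer is part of the restriction defining $h_c$. If it was $v_{ab}$, choose the restriction $h_c$ with $c\ne b$, which does not depend on $v_{ab}$. In either case six more queries are needed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
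We have $D(f_0)=1$. Let $D\coloneqq D(f_{i-1})$. For each of the twelve copies of $f_{i-1}$ in $f_i$, an adversary can answer the first $D-1$ queries so that both values of the copy remain possible. When a copy receives its $D$th query, we pass a query for its value to an adversary for $h$. We then fix all variables of the copy, consistently with the earlier answers, so that it takes the value returned. After fewer than $7D$ queries, at most six copies are fixed, and each other copy can still take either value. By Lemma~\ref{lem:h}, the adversary for $h$ can ensure that $f_i$ is undetermined at this point. Hence $D(f_i)\ge7D(f_{i-1})$.
\end{proof}

\subsection{Section~\ref{sec:weak}}

We show that each block evaluates the copy of $f_i$ selected by the gates around it. The two new priorities of a level provide the two fixpoints in the definition of $h$.

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
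Let $W$ be the block of level $i$ for $(g_k,\dots,g_{i+1})$, and let $\xi=(x_k,\dots,x_{i+1})$ be a sequence of bits. Let $\val(W,\xi)$ be the value of the copy of $f_i$ with labels $(g_k,x_k),\dots,(g_{i+1},x_{i+1})$, when each variable $(\lambda,x)$ has value $\beta_{\lambda,x}(\alpha_{\lambda,x})$.

Define a game $\mathcal G(W,\xi)$ as follows. It starts in state $o_i$ at the first position of $W$. It is stopped at all vertices with a state $y_j^e$ such that $j>i$, and Even wins there iff $e=x_j$. We only consider vertices reachable from the start. By inspection of the transitions, they lie within $W$. We prove by induction on $i$ that Even wins $\mathcal G(W,\xi)$ iff $\val(W,\xi)=1$. The lemma is the case $i=k$.

Let $i=0$, so that $W$ belongs to a leaf $\lambda$ and $\xi$ is a mode $x$. All plays are finite. From a state $p_j^e$, Even must choose a rule of $A_\lambda$ with head $[p_j^e]$, and Odd may challenge any letter of its body. She wins iff there is such a rule with body $y_1^{x_1}\cdots y_k^{x_k}$, that is, iff bit $j$ of $\alpha_{\lambda,x}$ is $e$. From $o_0$ she therefore wins iff $B_\lambda$ contains the rule for the mode $x$ and for $\eta=\alpha_{\lambda,x}$. This holds iff $\beta_{\lambda,x}(\alpha_{\lambda,x})=1$.

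Let $i>0$, and let $W_g$ for $g\in\Gamma$ be the sub-blocks of $W$. Put $u_g\coloneqq\val(W_g,\xi0)$ and $v_g\coloneqq\val(W_g,\xi1)$, so that $\val(W,\xi)=h(u,v)$. The largest priorities in the game are $2i$ and $2i-1$. They belong to the states $r_i$ and $z_i$ at the six markers of level $i$ in $W$. Stop the game also at these twelve vertices, with targets $R\in\{0,1\}^\Gamma$ for $r_i$ and $Z\in\{0,1\}^\Gamma$ for $z_i$.

Consider any position of the factor $c_i^{ab}W_{ab}$. From there, $y_i^0$ and $y_i^1$ walk left to the marker $c_i^{ab}$. Hence Even wins from $y_i^0$ iff $R_{ba}\lor R_{bc}$ holds, and from $y_i^1$ iff $Z_{ac}$ holds. These values do not depend on the position.

Now start the stopped game from $r_i$ or $z_i$ at $c_i^{ab}$; the two states have the same transition. If both values above are $1$, Even wins. If both are $0$, she loses. Otherwise, exactly one state $y_i^e$ is winning, and she wins iff she wins from $o_{i-1}$ at the start of $W_{ab}$. Plays from that vertex reach a state of level $i$ first through $y_i^0$ or $y_i^1$, and we may stop them there with the values just computed. The resulting game is $\mathcal G(W_{ab},\xi e)$. By the inductive hypothesis, its value is $u_{ab}$ if $e=0$ and $v_{ab}$ if $e=1$. In all cases, the value from $r_i$ or $z_i$ at $c_i^{ab}$ is
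\[
G_{ab}(R_{ba}\lor R_{bc},Z_{ac})=\Psi(R,Z)_{ab}.
\]

Apply Lemma~\ref{lem:fix} to the odd priority $2i-1$. When the game is stopped at the vertices of $r_i$ but not at those of $z_i$, the values of the latter are $\mu Z.\,\Psi(R,Z)$. Started from the vertices of $r_i$, that game has the same values, since the transitions coincide. A second application of Lemma~\ref{lem:fix}, to the even priority $2i$, shows that the values of $r_i$ in $\mathcal G(W,\xi)$ are $\nu R.\,\mu Z.\,\Psi(R,Z)=R^*$. By the transition of $o_i$, Even wins $\mathcal G(W,\xi)$ iff $h(u,v)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The automaton $\mathcal A_k$ has a constant number of states for each level $i\ge1$, and $O(m)=O(k)$ states for level $0$. Let $\mathcal B$ be an equivalent two-way automaton with $s$ states and $d$ priorities. By Lemma~\ref{lem:correct}, it accepts $w(\alpha,\beta)$ iff $\hat f_k(\alpha,\beta)=1$.

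This word has $n=2\cdot6^k+1\le3\cdot6^k$ segments, and $\lceil\log n\rceil\le5k$. Lemma~\ref{lem:protocol} gives a protocol for $\hat f_k$ with at most
\[
1+6s\cdot6^k(20sk)^d\le6^k(20sk)^{d+1}
\]
bits. By Theorem~\ref{thm:lift} and Lemma~\ref{lem:depth}, every such protocol needs at least $7^k/\kappa$ bits. Hence $(20sk)^{d+1}\ge(7/6)^k/\kappa$, which implies the stated bound. Weak and B\"uchi automata are covered by $d\le2$.
\end{proof}

\subsection{Section~\ref{sec:ufa}}

We first show that a random schedule works for a fixed set of cells, and then choose a few schedules that together work for all sets.

\begin{proof}[Proof of Lemma~\ref{lem:board}]
The family will consist of all $g^2$ scanners of type 1 and of scanners of type 0 chosen below. On the all-zero board, a scanner of type 1 finds a defect because $T\ge g$. A scanner of type 0 needs $gL$ columns, whereas $T<2L+g^2+g\le4L<gL$. This proves the first property, whichever schedules we choose.

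Let $F$ be a set of at most $K$ cells. For type 1, take a row containing at most $K/g^2=g/4$ cells of $F$. Divide it into consecutive windows of length $g/2$. Since $g/2-1>g/4$, every window has a cell that is not in $F$ and is not its last cell. Set one such cell in each window to $1$, and set the rest of the board to $0$. No two ones in the row are adjacent. Any $g$ consecutive cells of the row contain a whole window, and hence a one. So the row has no defect.

For type 0, consider any sequence $\rho_1,\dots,\rho_L$ of rows. Define columns $t_1\coloneqq1,t_2,\dots,t_{L+1}$ as follows, treating cells beyond column $T$ as lying outside $F$.
\begin{itemize}
\item Step $j$ is \emph{fast} if neither $(\rho_j,t_j)$ nor $(\rho_j,t_j+1)$ is in $F$. Then $t_{j+1}\coloneqq t_j+2$.
\item Otherwise step $j$ is \emph{slow}, and $t_{j+1}\coloneqq t_j+g$.
\end{itemize}
Call the sequence \emph{good for $F$} if it contains every row and has at most $g$ slow steps. A good sequence is a schedule, and its steps occupy at most $2L+g^2\le T$ columns. Set the two cells of each fast step to $1$ and all other cells to $0$. This board is zero on $F$. Different steps occupy disjoint sets of columns. The scanner of the schedule therefore reads exactly $11$ in each fast step and exactly $0^g$ in each slow step, and it accepts.

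Now choose $\rho_1,\dots,\rho_L$ independently and uniformly. Some row is missed with probability at most $g^2e^{-L/g^2}\le1/4$. Let $\phi(t)$ be the number of cells of $F$ in column $t$. The column $t_j$ is determined by $\rho_1,\dots,\rho_{j-1}$. Conditioned on these rows, step $j$ is slow with probability at most $(\phi(t_j)+\phi(t_j+1))/g^2$. The pairs $\{t_j,t_j+1\}$ are disjoint in every outcome, so
\[
\mathbb E[\text{number of slow steps}]\le\frac1{g^2}\,\mathbb E\Bigl[\sum_{j=1}^L\bigl(\phi(t_j)+\phi(t_j+1)\bigr)\Bigr]\le\frac{K}{g^2}=\frac g4.
\]
By Markov's inequality, there are more than $g$ slow steps with probability at most $1/4$. Thus the random sequence is good for $F$ with probability at least $1/2$.

There are at most $(g^2T+1)^K$ sets $F$. Choose $r\coloneqq\lfloor K\log(g^2T+1)\rfloor+1=g^{O(1)}$ sequences independently. For a fixed $F$, the probability that none is good is at most $2^{-r}<(g^2T+1)^{-K}$. By the union bound, some choice contains a good sequence for every $F$. We put into $\mathcal S$ the scanners of those sequences in this choice that are schedules.
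\end{proof}

The address makes the accepting scanner unique, and there are too many addresses for a small certificate to inspect them all.

\begin{proof}[Proof of Lemma~\ref{lem:sheet}]
There are $\ell g^2T+2^\ell\ell\tau=g^{O(1)}$ variables, in $\ell(T+\tau)=O(g^2\log^2g)$ columns.

For each address $a$ we define one scanner. For $i=1,\dots,\ell$ in turn, it reads the field $(a,i)$, checks that this names a scanner of type $a_i$ in $\mathcal S$, and simulates that scanner on board $i$. It accepts iff all checks succeed and all simulations accept. It stores only one name and one simulated state at a time, so it has $g^{O(1)}$ states. The union of the sets accepted by these $2^\ell=g^{O(1)}$ scanners is the set of $1$-inputs. Suppose that the scanners for $a\ne a'$ accept the same input, and choose $i$ with $a_i\ne a'_i$. Then board $i$ is accepted by scanners of both types, which is impossible. So the union is disjoint.

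By the first property in Lemma~\ref{lem:board}, the all-zero input is a $0$-input. Let $F$ be any set of at most $K$ variables. Since $2^\ell>K$, there is an address $a$ none of whose fields meets $F$. By the second property, for each $i$ we can choose board $i$ so that it is zero on $F$ and is accepted by a scanner of type $a_i$ in $\mathcal S$. Write the name of that scanner into the field $(a,i)$, and set all other fields to zero. The result is a $1$-input that is zero on $F$. Hence $F$ does not certify the all-zero input, and $C_0(\mathit{sheet}_g)>K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ufa}]
By Lemmas~\ref{lem:scanner} and~\ref{lem:sheet}, there is a constant $C$ with the following property. For every sufficiently large multiple $g$ of $4$, there is a UFA, and likewise a UBA, with at most $g^C$ states whose complement needs
\[
2^{\Omega\left(g^3/(g^2\log^2g)\right)}=2^{\Omega(g/\log^2g)}
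\]
nondeterministic states. Given $n$, take the largest such $g$ with $g^C\le n$. Then $g=\Theta(n^{1/C})$, and the theorem holds with $\varepsilon=1/(2C)$.
\end{proof}

\end{document}
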